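\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{{\sc Proposition}}
\newtheorem{cor}[prop]{{\sc Corollary}}
\newtheorem{lem}[prop]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Real zeros of Fekete polynomials]{Logarithmic lower bound on the number
of real zeros of Fekete polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fekete polynomial of a fundamental discriminant $D$ has at
least $c\log|D|$ zeros in $(0,1)$, outside a set of discriminants whose upper
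density tends to zero with $c$. The same holds for prime conductors. This
disproves the Baker--Montgomery conjecture that the number of such zeros is of
order $\log\log|D|$ for almost all $D$. The zeros are found by comparing mass
with periods on short intervals, as in lower bounds for the number of nodal
domains of eigenfunctions.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{JZ,Z}, Jung and Zelditch produce sign changes of Laplace
eigenfunctions along a curve. They show that for almost every member of an
orthonormal basis, the integral over a short arc is smaller than the integral of
the absolute value. In \cite{Z} this comparison gives a logarithmic lower bound
on the number of nodal domains. The purpose of this article is to apply it to a
different orthogonal family, the quadratic Dirichlet characters, and to decide a
conjecture on the real zeros of Fekete polynomials.

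We first recall the background. Let $D\neq1$ be a fundamental discriminant and
let $\chi_D=\left(\frac D\cdot\right)$ be the Kronecker symbol. The Fekete
polynomial is
$$F_D(z)=\sum_{m=1}^{|D|-1}\chi_D(m)z^m.$$
We denote by $N(D)$ the number of points of $(0,1)$ at which $F_D$ changes sign.
For an odd prime $q$ and $q^*=(-1)^{(q-1)/2}q$, the coefficients of $F_{q^*}$
are the Legendre symbols $\left(\frac mq\right)$.

Fekete noticed that $L(s,\chi_D)$ has no positive real zero if $F_D$ has no zero
in $(0,1)$, and P\'olya \cite{P} showed that $F_D$ can have such zeros. Baker
and Montgomery \cite{BM} proved that their number tends to infinity along a
density one set of discriminants. The Baker--Montgomery conjecture (see
\cite{BM,CGPS} and the formulation in \cite{KLM}) asserts that for almost all
$D$ the number of zeros of $F_D$ in $(0,1)$ is
\begin{equation}\label{CONJ}\asymp\log\log|D|.\end{equation}
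The best lower bound known to us is due to Klurman, Lamzouri and Munsch
\cite{KLM}, who obtained $\gg\log\log|D|/\log\log\log\log|D|$ zeros for almost
all $D$. Our main result shows that there are exponentially more zeros than
\eqref{CONJ} predicts.

\begin{theorem}\label{theo1}
For every $\epsilon>0$ there exist $c>0$ and $X_0$ such that, for $X\geq X_0$,
$$N(D)\geq c\log X$$
for all but a proportion $\epsilon$ of the fundamental discriminants with
$|D|\leq X$, resp.
$$N(q^*)\geq c\log X$$
for all but a proportion $\epsilon$ of the odd primes $q\leq X$.
\end{theorem}

The coefficients of the polynomial $F_D(z)/(1-z)$ are the partial sums of
$\chi_D$. By Descartes' rule of signs we obtain

\begin{cor}
Let $\psi(x)\to\infty$ arbitrarily slowly. Then
$N(D)\geq\log|D|/\psi(|D|)$ on a density one set of fundamental discriminants.
On the same set, the sums $\sum_{m\leq x}\chi_D(m)$ change sign at least
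$\log|D|/\psi(|D|)$ times for $x\leq|D|$. In particular, \eqref{CONJ} fails for
almost all $D$. The same statements hold for almost all prime conductors.
\end{cor}

\begin{rem}
The zeros in \cite{BM,KLM} are detected by the sign changes of
$\frac{L'}{L}(s,\chi_D)$ for real $s$ near $\frac12$. The conjecture that
$L'(s,\chi_D)$ has $\asymp\log\log|D|$ zeros in $[\frac12,1]$ is a separate
statement and is not affected by Theorem \ref{theo1}. The additional zeros of
$F_D$ come from the values at $\frac12+it$ with $t$ of order one. For the
partial sums up to $x$ of a Rademacher random multiplicative function, Aymone
\cite{A} has shown that the \emph{expected} number of sign changes is
$\gg\log x/(\log\log x)^{1/2+\epsilon}$.
\end{rem}

\begin{rem}
We expect $\log|D|$ to be the true order, but we do not prove a matching upper
bound. The general upper bound is $O(|D|^{1/2})$ \cite{BEK}; see \cite{KLM} for
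improvements on large families.
\end{rem}

\subsection{Notations for characters and logarithmic parameters}

Let $n$ be a large integer, which will be close to $\log\log X$, and put
\begin{equation}\label{PARAM} y=\exp(e^n),\qquad V=n^{20}e^n.\end{equation}
A positive integer is \emph{smooth} if all its prime factors are $\leq y$, and
\emph{rough} if all are $>y$. The letter $p$ denotes a prime.

Let $\chi:{\mathbb N}\to\{0,\pm1\}$ be a random completely multiplicative
function. We call it \emph{$n$-admissible} if there is another such function
$\xi$, with the $\xi(p)$ independent and symmetric and $\PP(\xi(p)=0)\leq1/p$,
such that
\begin{equation}\label{ADM}
|\E\chi(m)-\E\xi(m)|\leq e^{-500V}\qquad(m\leq e^{100V}).
\end{equation}
This orthogonality relation is the only property of the family that we use. It
takes the place of the Kuznecov sum formula in \cite{Z}. In \S\ref{FAMILIES} we
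deduce Theorem \ref{theo1} from

\begin{theorem}\label{theo2}
For every $\epsilon>0$ there exist $c>0$ and $n_0$ with the following property.
If $n\geq n_0$ and $\chi$ is $n$-admissible, then with probability at least
$1-\epsilon$ the function $f_\chi(z)=\sum_{m\geq1}\chi(m)z^m$ has at least $cV$
sign changes in $(0,1)$.
\end{theorem}

We use the variable $u$ defined by $z=\exp(-e^{-u})$, and set
$$G(u)=e^{-u/2}\sum_{m_1\ {\rm smooth}}\ \
\sum_{m_2\leq e^{2V},\ m_2\ {\rm rough}}\chi(m_1m_2)\exp(-m_1m_2e^{-u}).$$
Every integer up to $e^{2V}$ occurs as a product $m_1m_2$. Hence
\begin{equation}\label{GF}
G(u)=e^{-u/2}f_\chi(\exp(-e^{-u}))+O(e^{-V})\qquad(0\leq u\leq V),
\end{equation}
while $|G(u)|\ll e^{|u|}\exp(-e^{|u|})$ for $u\leq0$. We write
$\hat g(t)=\int g(u)e^{-itu}du$. For $s=\sigma+it$ with $\sigma\geq\frac12$,
termwise integration gives
\begin{equation}\label{MELLIN}
\int_\R G(u)e^{-(s-\frac12)u}du=\Gamma(s)Z(s)
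\sum_{m\leq e^{2V},\ m\ {\rm rough}}\frac{\chi(m)}{m^s},\qquad
Z(s)=\prod_{p\leq y}\Big(1-\frac{\chi(p)}{p^s}\Big)^{-1}.
\end{equation}

\subsection{Main new steps of the proof}

The interval $[0,V]$ plays the role of the curve in \cite{Z}, and the arcs are
the intervals $\beta_u=[u,u+\ell]$, where $\ell$ is a large constant. There are
three ingredients.

\begin{itemize}
\item (i) A lower bound for the mass of $G$, obtained from a variance estimate
and Chebyshev's inequality. \smallskip
\item (ii) An upper bound for the periods $\int_{\beta_u}G$. It requires
estimates which hold simultaneously on many frequency intervals, and as in
\cite{Z} we add up the exceptional sets. \smallskip
\item (iii) A substitute for the sup-norm estimate which converts $L^2$ mass
into $L^1$ mass. We use the $L^2$ norm of $G$ and the $L^4$ norm of a test
function which correlates with $G$.
\end{itemize}

In the next two statements $\chi$ is $n$-admissible.

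\begin{prop}\label{MASS}
For every $\epsilon>0$ there is $c>0$, depending only on $\epsilon$, with the
following property. Let $B\geq3$, $U=V/B$ and $n\geq n_0(\epsilon,B)$. Then with
probability at least $1-\epsilon$,
$$\|e^{-u/U}G\|_{L^{4/3}(\R)}\geq c\,U^{3/4}n^{-1/4}.$$
\end{prop}

\begin{prop}\label{PER}
For every $\epsilon>0$ there is $C$ such that for $n\geq n_0(\epsilon)$, with
probability at least $1-\epsilon$,
$$\int_\R|G|^2du\leq CVn^{-1/2},\qquad
\int_\R\Big|\frac1\ell\int_{\beta_u}G\Big|^2du\leq C\ell^{-1/2}Vn^{-1/2}
\quad(\forall\,\ell\geq1).$$
\end{prop}

Together the Propositions show that $|G|$ has average size $\asymp n^{-1/4}$ on
$[0,V]$, whereas its mean over $\beta_u$ has average size
$O(\ell^{-1/4}n^{-1/4})$. The factor $n^{-1/4}$ cancels in the comparison. So
for a large constant $\ell$, a positive proportion of the $\beta_u$ contain a
sign change. The details are in \S\ref{CONCLUSION}.

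The new difficulty is that the second moments over the family are dominated by
rare characters, so Chebyshev's inequality cannot be applied to them directly.
We insert weights which keep the partial Euler products below a barrier. This
device and the factor $n^{-1/4}$ come from Harper's work on random
multiplicative functions \cite{H1}; see also \cite{ABH} for second moments with
a barrier. Imitating conditioning on the small primes in a family of characters,
by means of smooth functions of prime sums, is also due to Harper \cite{H2}. The
comparison of $\int|f|$ with $|\int f|$ goes back to the work of Hardy,
Littlewood and Selberg on the zeta function (see \cite{S}). For other uses of it
in nodal problems we refer to \cite{GRS,WX}.

\section{Comparison with the random model}

Throughout, $U=V/B$, and $\sigma$ is either $\frac12$ or $\frac12+\frac1U$. The
integer $r$ is a large constant to be chosen in terms of $\epsilon$, and $n$ is
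large in terms of $\epsilon$, $r$ and $B$. Implied constants and the letter $C$
denote absolute constants unless a dependence is indicated. We write $\E^*$ for
the expectation after $\chi$ has been replaced by $\xi$.

Partial summation from
$\sum_{p\leq x}\frac1p=\log\log x+{\rm const}+O(\log^{-2}x)$ gives
\begin{equation}\label{PNT}
\sum_{a<p\leq b}p^{-2\sigma-i\tau}\ll\frac{|\tau|+|\tau|^{-1}}{\log a}
\qquad(2\leq a<b,\ \tau\neq0).
\end{equation}
Put
$$Y(t)=\sum_{p\leq y}\frac{\chi(p)}{p^\sigma}\cos(t\log p),\qquad
\Delta=\sum_{p\leq y}\frac{1-\chi(p)^2}{p}.$$
Let $Y_j(t)$, resp. $Y_{\leq j}(t)$, be the part of $Y(t)$ with
$e^{j-1}<\log p\leq e^j$, resp. $\log p\leq e^j$. Expanding the logarithm, we
get
\begin{equation}\label{LOGZ}
\Big|\log|Z(\sigma+it)|-Y(t)
-\frac12\sum_{p\leq y}\frac{\cos(2t\log p)}{p^{2\sigma}}\Big|
\leq\frac\Delta2+O(1).
\end{equation}
We always have $0\leq\Delta\ll n$. By \eqref{ADM} we have $\E\Delta\ll1$, so
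$\Delta\ll1/\epsilon$ with probability at least $1-\epsilon$.

\subsection{Smooth functions of prime sums}

A \emph{polynomial of size $s$} is an expression
$P=\sum_{m\leq e^{sV}}c_m\chi(m)$ with $\sum|c_m|\leq e^{sV}$. Sizes add under
multiplication, and \eqref{ADM} gives
\begin{equation}\label{POLY}
|\E P-\E^*P|\leq e^{-400V}\qquad\text{if $P$ has size }100.
\end{equation}
An \emph{additive statistic} is a sum
$\sum_{p\leq y}(a_p\chi(p)+b_p\chi(p)^2+c_p)$ with real coefficients satisfying
$|a_p|\leq10p^{-1/2}$ and $|b_p|,|c_p|\leq10/p$. Examples are the $Y_j(t)$ and
the real and imaginary parts of $\log Z(\sigma+it)+\Delta/2$.

For $\Phi(x)=\int e^{i\theta\cdot x}d\nu(\theta)$ on $\R^L$, put
$\|\Phi\|=\int e^{|\theta|}d|\nu|(\theta)$. This norm is submultiplicative.

\begin{lem}\label{TRANSFER}
Let $S=(S_1,\dots,S_L)$ be additive statistics with $L\leq10n$. Let
$\|\Phi\|\leq e^{n^5}$ and let $P$ have size $10$. Then
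$$|\E\,\Phi(S)P-\E^*\Phi(S)P|\ll e^{-n^6}\big(1+(\E^*|P|^2)^{1/2}\big).$$
\end{lem}

\begin{proof}
By \eqref{POLY}, $\E|P|^2\leq\E^*|P|^2+1$. The set $|\theta|>n^7$ has
$|\nu|$-measure at most $e^{n^5-n^7}$, so its contribution is acceptable.

Let $|\theta|\leq n^7$ and $q=n^{18}$. We replace $e^{i\theta\cdot S}$ by its
Taylor polynomial of degree $q-1$, with error at most $|\theta\cdot S|^q/q!$.
Both the Taylor polynomial and $(\theta\cdot S)^{2q}$ have size $1$, since
$y^{4q}\leq e^V$. By Khintchine's inequality,
$(\E^*S_l^{2q})^{1/2q}\ll\sqrt{qn}$ for each $l$, and so
$(\E^*(\theta\cdot S)^{2q})^{1/2q}\ll n^{17}$. By \eqref{POLY}, the $L^2$ norm of
the error is therefore at most $(Cn^{17}/q)^q\leq e^{-q}$ under either law.
Apply Cauchy--Schwarz to the error times $P$, apply \eqref{POLY} to the Taylor
polynomial times $P$, and integrate in $\theta$.
\end{proof}

\subsection{Uniformity in the frequency}

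Let $\ch(x)=\sum_{0\leq q\leq n^4}x^{2q}/(2q)!$. Then $\ch\leq\cosh$ and
$|\ch'|\leq2\ch$. Moreover,
$$\ch(x)\geq\tfrac14e^x\quad(0\leq x\leq n^3),\qquad
\ch(x)\geq(x/2n)^{2n}\quad(x\geq0).$$

\begin{lem}\label{MAX}
Let $1\leq j\leq n$, let $\mathcal P$ be a set of primes with $\log p\leq e^j$,
and let $I$ be an interval with $e^{-j}\leq|I|\leq1$. For $\theta\in\R$ put
$$S(t)=\sum_{p\in\mathcal P}\frac{\chi(p)}{p^\sigma}\cos(t\log p+\theta),\qquad
v=\sup_{t\in I}\sum_{p\in\mathcal P}\frac{\cos^2(t\log p+\theta)}{p^{2\sigma}}.$$
Then for $0<\alpha\leq4$ and $x\geq0$,
$$\PP\big(\sup_I|S|\geq x\big)\ll\frac{|I|\,e^{j+\alpha^2v/2}}{\ch(\alpha x)}.$$
\end{lem}

\begin{proof}
By the fundamental theorem of calculus,
$$\sup_I\ch(\alpha S)\leq\int_I\ch(\alpha S)\big(|I|^{-1}+2\alpha|S'|\big)dt
\ll e^j\int_I\ch(\alpha S)\big(1+(e^{-j}S')^2\big)dt.$$
The last integrand has size $1$, so by \eqref{POLY} we may estimate its mean
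using $\E^*$. It is at most $2\cosh(\alpha S)\cosh(e^{-j}S')$. We have
$\E\exp(\sum a_p\xi(p))\leq\exp(\frac12\sum a_p^2)$ for real $a_p$. The
coefficients of $\alpha S\pm e^{-j}S'$ have square sum at most
$\alpha^2v+O(1)$, because $\sum_{p\in\mathcal P}(\log p)/p\ll e^j$. Markov's
inequality completes the proof.
\end{proof}

Apply the Lemma to the real and imaginary parts of
$\sum_{p\leq y}\chi(p)p^{-\sigma-it}$ on $[b,b+1]$, $b=0,1,2,\dots$, with
$\alpha=1$ and $x=(n^2+b)/4$. The exceptional probabilities add up to
$\ll e^{2n}\sum_b(8n/(n^2+b))^{2n}=o(1)$. Hence with probability $1-o(1)$,
\begin{equation}\label{CRUDE}
|\log Z(\sigma+it)|+\Delta\leq\tfrac34n^2+|t|\qquad(\forall\,t\in\R).
\end{equation}

\subsection{Sums over rough numbers}

Let $\mcal_0$, resp. $\mcal_1$, be the set of rough numbers up to $e^{2V}$,
resp. $e^U$. Let
$$\mcal_2=\{pm:\ e^U<p\leq e^{2U},\ m\in\mcal_1\}\subset\mcal_0.$$
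For $a,b\in\{0,1,2\}$ define
$$R_a(t)=\sum_{m\in\mcal_a}\chi(m)m^{-\sigma-it},\qquad
\rho_{ab}=\sum_{m\in\mcal_a\cap\mcal_b}m^{-2\sigma}.$$
Each $R_a(t)$ has size $2$. For $T\geq e^n$, the sum of $1/m$ over rough
$m\leq e^T$ lies between $\prod_{p\leq y}(1-\frac1p)\sum_{m\leq e^T}\frac1m$ and
$\prod_{y<p\leq e^T}(1-\frac1p)^{-1}$, so it is $\asymp Te^{-n}$. Therefore
\begin{equation}\label{RHO}
\rho_{00}\ll Ve^{-n},\qquad \rho_{11}\asymp\rho_{02}\asymp Ue^{-n}.
\end{equation}

\begin{lem}\label{ROUGH}
For all real $t$ we have $\E^*|R_a(t)|^8\ll n^C$. Put
$Q_{ab}=R_a\overline{R_b}$. Then
\begin{align*}
\E^*Q_{ab}(t)&=\rho_{ab}+O(e^{-n/3})&&(e^{-n/2}\leq|t|\leq n^3),\\
\E^*Q_{ab}(t)\overline{Q_{ab}(t')}&=\rho_{ab}^2+O(e^{-n/3})
&&(t,t'\in[1,2],\ |t-t'|\geq e^{-n/2}).
\end{align*}
\end{lem}

\begin{proof}
Each moment is a sum of terms $\E\xi(m_1\cdots m_q)\prod_cm_c^{-\sigma-it_c}$
with $q\leq8$. A term vanishes unless $m_1\cdots m_q$ is a square. The sum of
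$(m_1\cdots m_q)^{-1/2}$ over all tuples with square product and with prime
factors in $(y,e^{2V}]$ is
\begin{equation}\label{ABS}
\prod_{y<p\leq e^{2V}}\big(1+O(1/p)\big)\ll n^C.
\end{equation}
This proves the first claim.

For the other two, the frequencies $t_c$ are $(t,-t)$, resp. $(t,-t,-t',t')$.
With total error $O(n^CV/y)$ we may replace $\E\xi(m_1\cdots m_q)$ by $1$ on
squares, and discard the tuples whose product is divisible by some $p^4$. Each
prime that occurs now occurs exactly twice, in positions $c\leq c'$, and
contributes the factor $p^{-2\sigma-i\tau}$ with $\tau=t_c+t_{c'}$. Either
$\tau=0$ or $e^{-n/2}\leq|\tau|\leq2n^3$.

Consider the tuples in which some prime has $\tau\neq0$. Fix the positions of
the largest such prime $p$, and fix all the other primes together with their
positions. By the definition of the $\mcal_a$, the prime $p$ then runs over the
primes of an interval in $(y,e^{2V}]$, with the $O(V)$ primes already used
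removed. By \eqref{PNT} the sum over $p$ is $O(e^{-n/2})$. By \eqref{ABS}, these
tuples contribute $O(n^Ce^{-n/2})$ in all.

The remaining tuples have $m_1=m_2$ squarefree, resp. $m_1=m_2$ and $m_3=m_4$
with $m_1m_3$ squarefree. Dropping the squarefree condition costs $O(n^C/y)$ and
gives $\rho_{ab}$, resp. $\rho_{ab}^2$.
\end{proof}

\subsection{Review of ballot estimates}

Let $\zeta_1,\zeta_2,\dots$ be independent with density
$\gamma(x)=\pi^{-1/2}e^{-x^2}$, and let $T_l=\zeta_1+\dots+\zeta_l$. The
classical ballot estimate (see for instance \cite{H1,PP}) is
\begin{equation}\label{B1}
\PP(T_l\leq a\ \ \forall\,l\leq m)\ll(1+a)(m+1)^{-1/2}\qquad(a\geq0).
\end{equation}
Pemantle and Peres \cite[Theorem 3.2]{PP} prove the following for random walks
with mean zero and finite variance. If $f$ is a positive increasing sequence
with $\sum f(l)l^{-3/2}<\infty$, then there is $l_0$ such that, for $m\geq l_0$,
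$$\PP(T_l\leq f(l),\ 1\leq l\leq m)\ll m^{-1/2}\ll
\PP(T_l\leq-f(l),\ l_0\leq l\leq m).$$
We use this with $f(l)=l^{1/4}$.

\begin{lem}
There is an absolute constant $A$ such that for all $m\geq0$ and $a\geq0$,
\begin{align}
\PP(T_l\leq a+l^{1/4}\ \ \forall\,l\leq m)&\ll e^{Ca}(m+1)^{-1/2},\label{B2}\\
\PP(T_l\leq A-l^{1/4},\ |\zeta_l|\leq A+l\ \ \forall\,l\leq m)
&\asymp(m+1)^{-1/2}.\label{B3}
\end{align}
\end{lem}

\begin{proof}
For \eqref{B2}, precede the walk by $\lceil a\rceil$ steps, each $\leq-1$. This
costs a factor $e^{-O(a+1)}$ in probability, and the new walk stays below
$l^{1/4}$.

The upper bound in \eqref{B3} follows from \eqref{B1}. For the lower bound we
may assume $m\geq l_0$. Let $\mathcal E$ be the event that $T_l\leq-l^{1/4}$ for
$l_0\leq l\leq m$. For $l\leq m$, condition on the first $l'=\max(l,l_0)$ steps
and use \eqref{B1}. For $A'\geq1$ this gives
$$\PP(\mathcal E,\ |\zeta_l|>A'+l)\ll
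\frac{\E\big[(1+|T_{l'}|)\one_{|\zeta_l|>A'+l}\big]}{(m-l'+1)^{1/2}}
\ll\frac{e^{-A'-l}}{(m-l'+1)^{1/2}}.$$
The sum over $l$ is $O(e^{-A'}m^{-1/2})$, which is at most
$\frac12\PP(\mathcal E)$ for a large absolute $A'$. On the rest of $\mathcal E$,
the conditions in \eqref{B3} hold with $A=l_0(A'+l_0+1)$.
\end{proof}

\subsection{Barrier weights}

Let $\eta_j$ be independent centered Gaussians of variance $j^{-4}$, independent
of $\chi$ and $\xi$, and put $\tilde Y_j(t)=Y_j(t)+\eta_j$. When two frequencies
$t,t'$ occur, we use independent copies of $\eta_j$ for them. We say that $\tau$
is \emph{resolved at level $j$} if $|\tau|+|\tau|^{-1}\leq10e^jj^{-4}$.

\begin{lem}\label{GAUSS}
Let $r<j\leq n$ and replace $\chi$ by $\xi$. If $2t$ is resolved at level $j$,
then $\tilde Y_j(t)$ has density $(1+O(j^{-2}))\gamma(x)$ on $[-j,j]$. If $2t$,
$2t'$ and $t\pm t'$ are all resolved at level $j$, then
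$(\tilde Y_j(t),\tilde Y_j(t'))$ has density
$(1+O(j^{-2}))\gamma(x)\gamma(x')$ on $[-j,j]^2$.
\end{lem}

\begin{proof}
We prove the second statement; the first is the same with one variable. Put
$b_p=p^{-\sigma}(\theta_1\cos(t\log p)+\theta_2\cos(t'\log p))$. Then
$\E e^{ib_p\xi(p)}=e^{-b_p^2/2}+O(b_p^4+b_p^2/p)$. So the characteristic
function of $(Y_j(t),Y_j(t'))$ is
$$\exp\Big(-\frac12\sum_{e^{j-1}<\log p\leq e^j}b_p^2\Big)
+O\big((1+|\theta|^4)\exp(-e^{j-1})\big).$$
Multiply by $\exp(-\frac12j^{-4}|\theta|^2)$ and invert the Fourier transform.
The density differs by $O(j^{12}\exp(-e^{j-1}))$ from a centered Gaussian
density. The sum of $p^{-2\sigma}$ over the block is
$1+O(e^{-j}+e^j/U)=1+O(j^{-4})$. Together with \eqref{PNT}, this shows that the
covariance matrix is $\frac12{\rm Id}+O(j^{-4})$. The claim follows, since
$\gamma(x)\gamma(x')\gg e^{-2j^2}$ on $[-j,j]^2$.
\end{proof}

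For $r\leq k\leq n$ and a Borel set $\wcal\subset\R^{n-k}$, define
$$\omega_{k,\wcal}(t)=\E_\eta\Big[\exp\Big(2\sum_{k<j\leq n}\tilde Y_j(t)\Big)\,
\one\big\{(\tilde Y_{k+l}(t)-1)_l\in\wcal,\ \
|\tilde Y_j(t)|\leq j\ \ (k<j\leq n)\big\}\Big].$$
Only the $\eta_j$ are averaged here, so $\omega_{k,\wcal}(t)$ is a function
$\Phi$ of the $Y_j(t)$. It is the convolution of a function with $L^1$ norm at
most $e^{3n^2}$ and a Gaussian with variances at least $n^{-4}$. Hence
\begin{equation}\label{NORM}\|\Phi\|\leq e^{O(n^4)}.\end{equation}

Put
$$M(k,\wcal)=e^{n-k}\,\PP\big((\zeta_l)_{l\leq n-k}\in\wcal,\ \
|\zeta_l+1|\leq k+l\ \ \forall\,l\leq n-k\big).$$
Suppose that $2t$ is resolved at all levels in $(k,n]$. Different levels are
independent under $\E^*$, and $e^{2x}\gamma(x)=e\,\gamma(x-1)$. So Lemma
\ref{GAUSS} gives
\begin{equation}\label{ONE}
\E^*\omega_{k,\wcal}(t)=(1+O(1/r))M(k,\wcal).
\end{equation}
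If in addition $k'\geq k$, and $2t'$ and $t\pm t'$ are resolved at all levels in
$(k',n]$, then
\begin{equation}\label{TWO}
\E^*\omega_{k,\wcal}(t)\,\omega_{k',\wcal'}(t')
=(1+O(1/r))M(k,\wcal)M(k',\wcal').
\end{equation}

\section{Proof of Proposition \ref{MASS}}

In this section $\sigma=\frac12+\frac1U$ and $t,t'\in[1,2]$. Let $\wcal$ be the
event in \eqref{B3} with $m=n-r$, and put
$$\omega=\omega_{r,\wcal},\qquad M=M(r,\wcal),\qquad\rho=\rho_{02}.$$
We take $r\geq A+1$, so that $|\zeta_l+1|\leq r+l$ holds on $\wcal$. Then
$\omega\ll e^{2n}$, and by \eqref{B3} and \eqref{RHO},
\begin{equation}\label{SIZE}
M\asymp e^{n-r}n^{-1/2},\qquad\rho M\asymp e^{-r}Un^{-1/2}.
\end{equation}

\subsection{The variance estimate}

\begin{lem}\label{VAR}
We have
\begin{align*}
\int_1^2\!\!\int_1^2\E^*\omega(t)\omega(t')\,dt\,dt'&\leq(1+O(1/r))M^2,\\
\iint_{|t-t'|\leq e^{-n/2}}\E^*\omega(t)\omega(t')\,dt\,dt'
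&\ll\exp(-n^{1/4})M^2.
\end{align*}
\end{lem}

\begin{proof}
The numbers $2t$, $2t'$ and $t+t'$ are resolved at all levels $j>r$. If
$|t-t'|\geq j^4e^{-j}$ for all $j\in(r,n]$, then so is $t-t'$, and the integrand
is $(1+O(1/r))M^2$ by \eqref{TWO}.

Otherwise let $k=r+h$ be the largest $j\leq n$ with $|t-t'|<j^4e^{-j}$. The
pairs with a given $h\geq1$ have measure $\ll r^4h^4e^{-r-h}$. On $\wcal$ we
have $-h(A+h)\leq T_h\leq A-h^{1/4}$. We use the upper bound on $T_h$ to
estimate the first $h$ factors of the exponential in $\omega(t')$, and the lower
bound to relax the barrier on the later steps. This gives
$$\omega(t')\ll e^{2h-2h^{1/4}}\omega_{k,\wcal'}(t'),$$
where $\wcal'$ is the event that the walk stays below $A+h(A+h)$. By \eqref{TWO}
and \eqref{B1},
$$\E^*\omega(t)\omega(t')\ll
Me^{2h-2h^{1/4}}\frac{e^{n-k}h^2}{(n-k+1)^{1/2}}
\ll M^2e^{h-2h^{1/4}}h^2\Big(\frac n{n-k+1}\Big)^{1/2}.$$
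So these pairs contribute
$$\ll M^2r^4e^{-r}h^6e^{-2h^{1/4}}\Big(\frac n{n-k+1}\Big)^{1/2}.$$
The sum over $h$ is $O(M^2r^4e^{-r})$, which proves the first claim. If
$|t-t'|\leq e^{-n/2}$ then $h\geq n/3$, and the second claim follows.
\end{proof}

Now consider
$$J=\int_1^2\omega(t)R_0(t)\overline{R_2(t)}\,dt.$$
Under $\E^*$ the weights are independent of the sums over rough numbers. By
\eqref{ONE} and Lemmas \ref{ROUGH} and \ref{VAR},
$$\E^*J=(1+O(1/r))\rho M,\qquad\E^*|J|^2\leq(1+O(1/r))(\rho M)^2.$$
For the pairs with $|t-t'|\leq e^{-n/2}$ we have used the bound $n^C$ of Lemma
\ref{ROUGH}, which is absorbed by $\exp(-n^{1/4})$. By \eqref{NORM} and Lemma
\ref{TRANSFER}, applied for fixed $t,t'$, the same estimates hold for $\E$.
Chebyshev's inequality then gives
\begin{equation}\label{JBIG}
\PP\big(|J|\geq\tfrac12\rho M\big)\geq1-O(1/r).
\end{equation}

\subsection{The test function}

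Let $\eta$ be a standard complex Gaussian, and put
$$e_n(z)=\E_\eta\big[e^{z+\eta}\one_{|z+\eta|\leq2n^2}\big].$$
Then $|e_n(z)|\ll|e^z|$ for all $z$. Since $\E_\eta e^\eta=1$, we have
$e_n(z)=e^z(1+O(e^{-n^3}))$ for $|z|\leq n^2$. As a function on $\R^2$ it
satisfies $\|e_n\|\leq e^{O(n^2)}$. Define $g\in L^2(\R)$ by
$$\hat g(t)=a(t)R_2(t),\qquad
a(t)=\one_{[1,2]}(t)\,\frac{\omega(t)}{\overline{\Gamma(\sigma+it)}}\;
e_n\Big(-\overline{\log Z(\sigma+it)}-\frac\Delta2\Big).$$
By \eqref{LOGZ} and \eqref{PNT}, the last factor is $O(e^{-Y(t)})$. Also
$\omega(t)\ll e^{2Y(t)-2Y_{\leq r}(t)}\ll_re^{2Y(t)}$. Hence for every $\chi$,
\begin{equation}\label{AOM}|a(t)|^2\ll_r\omega(t).\end{equation}

\begin{lem}\label{FOUR}
$\E\|g\|_4^4\ll_rU/n$.
\end{lem}

\begin{proof}
Up to a constant factor, $\|g\|_4^4$ is the integral of
$\hat g(t_1)\hat g(t_2)\overline{\hat g(t_3)\hat g(t_1+t_2-t_3)}$ over
$[1,2]^3$. By Lemmas \ref{TRANSFER} and \ref{ROUGH}, we may replace $\E$ by
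$\E^*$ with error $o(1)$.

Let $\hat g_1=aR_1$. Then $g_1$ depends only on the primes up to $e^U$, and
$$g(u)=\sum_{e^U<p\leq e^{2U}}\chi(p)p^{-\sigma}g_1(u-\log p).$$
Averaging first over the primes in this sum, we get
$$\E^*|g(u)|^4\leq3\,\E^*w(u)^2,\qquad
w(u)=\sum_{e^U<p\leq e^{2U}}\frac{|g_1(u-\log p)|^2}{p}.$$
We have $\int w\ll\|g_1\|_2^2$. By Chebyshev's upper bound for primes, those $p$
in the sum with $\log p$ in a given unit interval satisfy $\sum1/p\ll1/U$. Since
$\hat g_1$ is supported in $[1,2]$,
$$\sum_{b\in\mathbb Z}\sup_{[b,b+1]}|g_1|^2\ll\|g_1\|_2^2+\|g_1'\|_2^2
\ll\|g_1\|_2^2.$$
Thus $\sup w\ll U^{-1}\|g_1\|_2^2$, and
$\E^*\|g\|_4^4\ll U^{-1}\E^*\|g_1\|_2^4$. Finally, by \eqref{AOM} and Lemmas
\ref{ROUGH} and \ref{VAR},
$$\E^*\|g_1\|_2^4\ll_r\int_1^2\!\!\int_1^2\E^*[\omega(t)\omega(t')]\;
\E^*\big[|R_1(t)|^2|R_1(t')|^2\big]\,dt\,dt'\ll(\rho_{11}M)^2\ll\frac{U^2}n.
\qedhere$$
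\end{proof}

\subsection{Completion of the proof of Proposition \ref{MASS}}

Fix $r$ so large that the exceptional probability in \eqref{JBIG} is at most
$\epsilon/2$. This choice does not depend on $B$. By Markov's inequality, Lemma
\ref{FOUR}, Lemma \ref{ROUGH} and \eqref{POLY}, with probability at least
$1-\epsilon$ we have \eqref{CRUDE} together with
$$|J|\geq\tfrac12\rho M,\qquad\Delta\ll_\epsilon1,\qquad
\|g\|_4\ll_\epsilon(U/n)^{1/4},\qquad\int_1^2|R_0R_2|\,dt\leq e^n.$$
By \eqref{CRUDE}, the argument of $e_n$ in $a(t)$ has modulus at most $n^2$.
Parseval's identity and \eqref{MELLIN} therefore give
$$2\pi\int_\R e^{-u/U}G\,\bar g\,du
=e^{-\Delta/2}\int_1^2\omega R_0\overline{R_2}\,\big(1+O(e^{-n^3})\big)dt
=e^{-\Delta/2}J+o(1).$$
By \eqref{SIZE}, the right side is $\gg_\epsilon Un^{-1/2}$ in modulus.
H\"older's inequality now yields
$\|e^{-u/U}G\|_{4/3}\gg_\epsilon U^{3/4}n^{-1/4}$, with a constant independent
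of $B$. \qed

\section{Proof of Proposition \ref{PER}}

In this section $\sigma=\frac12$. Averaging over $\beta_u$ multiplies
$|\hat G(t)|^2$ by $(\sin(\ell t/2)/(\ell t/2))^2\ll(\ell|t|)^{-1/2}$. Since $G$
is real, by Plancherel's theorem and \eqref{MELLIN} it suffices to prove that,
with probability at least $1-\epsilon$,
\begin{equation}\label{GOAL}
\int_0^\infty|\Gamma(\tfrac12+it)Z(\tfrac12+it)R_0(t)|^2(1+t^{-1/2})\,dt
\ll_\epsilon Vn^{-1/2}.
\end{equation}

\subsection{Decomposition of the frequency axis}

We cover $[0,5n^2]$ by intervals $I$ of two types, and attach to each an integer
$\kappa$ and two numbers $x_I,a_I$.

\begin{itemize}
\item The \emph{low} intervals are $[e^{-\kappa},e^{1-\kappa}]$ for
$1\leq\kappa<n$, and $[0,e^{1-n}]$ with $\kappa=n$. Here $x_I=\kappa/8$ and
$a_I=\sqrt\kappa$. \smallskip
\item The \emph{high} intervals are $[b,b+1]$ for $1\leq b<5n^2$, with
$\kappa=\lceil\log(b+1)\rceil$. Here $x_I=5\kappa$ and $a_I=2\kappa$.
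\end{itemize}

Put $k=\min(n,\kappa+\lceil\sqrt\kappa\rceil+r)$. For $t\in I$ and large $r$,
the number $2t$ is resolved at all levels in $(k,n]$. Splitting the sum at
$\log p=e^\kappa$ and using \eqref{PNT}, we get
$\sum_{p\leq y}p^{-1}\cos(2t\log p)\leq\kappa+O(1)$. So by \eqref{LOGZ},
\begin{equation}\label{ZUP}
|Z(\tfrac12+it)|^2\ll e^{\Delta+\kappa+2Y(t)}\qquad(t\in I).
\end{equation}

\subsection{Uniformity over the intervals}

We claim that if $r$ and then $a_0$ are large in terms of $\epsilon$, then with
probability at least $1-\epsilon/4$ the following hold for every $I$ and every
$t\in I$:
\begin{align}
Y_{\leq k}(t)&\leq x_I+a_0,\label{E1}\\
|Y_j(t)|&\leq j-1&&(k<j\leq n),\label{E2}\\
Y_{k+1}(t)+\dots+Y_{k+l}(t)&\leq l+l^{1/4}+a_I+a_0&&(1\leq l\leq n-k).\label{E3}
\end{align}
Each exceptional set is estimated by Lemma \ref{MAX}. Note that
$|I|e^k\ll_re^{\sqrt\kappa}$ for a low interval, and $k\leq2\kappa+r$ for a high
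one.

For \eqref{E1} we have $v\leq k+O(1)$. On a low interval we take
$\alpha=\frac18$, and the exceptional probability is
$\ll_re^{-a_0/8}e^{2\sqrt\kappa-\kappa/128}$. On a high interval we take
$\alpha=1$, and it is $\ll_re^{-a_0}e^{-2\kappa}\leq e^{-a_0}b^{-2}$.

For \eqref{E2} we have $v\ll1$, and we take $\alpha=4$. The exceptional
probability is $\ll\sum_{k<j\leq n}e^{-3j}\ll e^{-3r-3\kappa}$.

For \eqref{E3} we have $v=l/2+O(1)$, because $2t$ is resolved at the levels
involved. We take $\alpha=2$ and sum over $l$. The exceptional probability is
$$\ll|I|e^ke^{-2a_I-2a_0}\sum_{l\geq1}e^{-2l^{1/4}}.$$
This is $\ll_re^{-2a_0-\sqrt\kappa}$ on a low interval and
$\ll_re^{-2a_0}b^{-2}$ on a high one.

Adding these bounds over all $I$ gives $O(e^{-3r})+O_r(e^{-a_0/8})$, which
proves the claim. Let $\Omega$ be the event that \eqref{E1}--\eqref{E3} and
\eqref{CRUDE} hold and that $\Delta\leq C/\epsilon$. For a suitable $C$ we have
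$\PP(\Omega)\geq1-\epsilon/2$.

\subsection{The second moment on $\Omega$}

Let $\wcal_I$ be the event that $T_l\leq l^{1/4}+a_I+a_0+1$ for all $l\leq n-k$.
By Kolmogorov's inequality, with probability at least $\frac12$ all the partial
sums $\eta_{k+1}+\dots+\eta_j$ lie in $[-\frac12,\frac12]$. So \eqref{E2} and
\eqref{E3} imply that $\exp(2\sum_{k<j\leq n}Y_j(t))\ll\omega_{k,\wcal_I}(t)$.
Combining this with \eqref{ZUP} and \eqref{E1}, we get
$$\one_\Omega|Z(\tfrac12+it)|^2\ll_\epsilon
e^{\kappa+2x_I}\omega_{k,\wcal_I}(t)\qquad(t\in I).$$
By Lemma \ref{TRANSFER}, \eqref{ONE} and \eqref{B2},
$$\E\big[\omega_{k,\wcal_I}(t)|R_0(t)|^2\big]\ll_\epsilon
\frac{e^{n-k+Ca_I}}{(n-k+1)^{1/2}}\,\E^*|R_0(t)|^2+e^{-n^5}.$$
If $\kappa\leq n/3$, then $n-k\gg n$, and $\E^*|R_0(t)|^2\ll Ve^{-n}$ by Lemma
\ref{ROUGH} and \eqref{RHO}. If $\kappa>n/3$, we use the bound $n^C$ instead and
lose only a power of $\kappa$. Since $k\geq\kappa$, in both cases
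$$\E\big[\one_\Omega|Z(\tfrac12+it)R_0(t)|^2\big]\ll_\epsilon
\kappa^Ce^{2x_I+Ca_I}\,Vn^{-1/2}\qquad(t\in I).$$

On a low interval we have $\int_I(1+t^{-1/2})dt\ll e^{-\kappa/2}$. On a high
interval we have $|\Gamma(\frac12+it)|^2\ll e^{-\pi b}$. Hence the part of the
integral \eqref{GOAL} with $t\leq5n^2$, multiplied by $\one_\Omega$, has
expectation
$$\ll_\epsilon Vn^{-1/2}\Big(\sum_{\kappa\geq1}\kappa^Ce^{-\kappa/4+C\sqrt\kappa}
+\sum_{b\geq1}b^Ce^{-\pi b}\Big)\ll Vn^{-1/2}.$$
For $t>5n^2$ we use \eqref{CRUDE} and $\E|R_0(t)|^2\ll n^C$. The corresponding
expectation is $\ll n^Ce^{2n^2}\int_{5n^2}^\infty e^{(2-\pi)t}dt=o(1)$. Markov's
inequality now gives \eqref{GOAL}. \qed

\section{Conclusion of proof}\label{CONCLUSION}

\subsection{Proof of Theorem \ref{theo2}}

In this subsection the constants depend on $\epsilon$. We apply Propositions
\ref{MASS} and \ref{PER} with $\epsilon/2$, and work on the event where both
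conclusions hold. By H\"older's inequality,
$$\|e^{-u/U}G\|_{L^{4/3}(V,\infty)}\leq U^{1/4}e^{-B}\|G\|_2
\ll B^{1/2}e^{-B}\,U^{3/4}n^{-1/4}.$$
The norm over $u<0$ is $O(1)$. The constant in Proposition \ref{MASS} does not
depend on $B$, so we can fix $B=B(\epsilon)$ so large that
$\|G\|_{L^{4/3}(0,V)}\gg V^{3/4}n^{-1/4}$. Since
$\|G\|_{4/3}^2\leq\|G\|_1\|G\|_2$ on $(0,V)$, it follows that
\begin{equation}\label{LONE}\int_0^V|G|\,du\gg Vn^{-1/4}.\end{equation}

Let $K$ be the number of sign changes of $f_\chi(\exp(-e^{-u}))$ in $(0,V)$. Let
$\mathcal B$ be the set of $u\in[0,V-\ell]$ for which $\beta_u$ contains one of
them, so that $|\mathcal B|\leq K\ell$. For the other $u\in[0,V-\ell]$,
\eqref{GF} gives
$$\int_{\beta_u}|G|=\Big|\int_{\beta_u}G\Big|+O(\ell e^{-V}).$$
We have
$$\int_0^V|G|\leq\int_0^{V-\ell}\Big(\frac1\ell\int_{\beta_u}|G|\Big)du
+(2\ell)^{1/2}\|G\|_2.$$
Apply Cauchy--Schwarz separately on $\mathcal B$ and on its complement, and use
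Proposition \ref{PER}. This gives
$$\int_0^V|G|\ll\ell^{-1/4}Vn^{-1/4}+\big((K+1)\ell V\big)^{1/2}n^{-1/4}+1.$$
If $\ell$ is a sufficiently large constant, the first term is less than half of
the lower bound \eqref{LONE}. Therefore $K\gg V$. \qed

\subsection{Proof of Theorem \ref{theo1}}\label{FAMILIES}

Let $n$ be the largest integer with $1000V\leq\log X$. Then $V\gg\log X$. For an
integer $d$, let $\chi_d$ be the completely multiplicative function whose value
at $p$ is the Kronecker symbol $\left(\frac dp\right)$. If $d=D\neq1$ is a
fundamental discriminant, then $f_{\chi_D}(z)=F_D(z)/(1-z^{|D|})$. So
$f_{\chi_D}$ and $F_D$ have the same sign changes in $(0,1)$.

First choose $d$ uniformly among the integers in $[-X,X]$. Let the $\xi(p)$ be
independent and symmetric with $\PP(\xi(p)=0)=1/p$. The function
$d\mapsto\chi_d(m)$ has period $8m$, and by the Chinese remainder theorem its
mean over a period is $\E\xi(m)$. Thus $\E\chi_d(m)=\E\xi(m)+O(m/X)$, and
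$\chi_d$ is $n$-admissible. By Theorem \ref{theo2}, there are $O(\epsilon X)$
exceptional $d$. The fundamental discriminants have positive density, so the
first assertion follows after renaming $\epsilon$.

For prime conductors we use Selberg's weights (see \cite[\S3.2]{MV}). There are
real numbers $\lambda_b$, $b\leq X^{1/10}$, with $\lambda_1=1$ and
$|\lambda_b|\leq1$, such that
$$\nu(d)=\Big(\sum_{b\mid d,\ b\leq X^{1/10}}\lambda_b\Big)^2
\quad\text{satisfies}\quad\sum_{|d|\leq X}\nu(d)\ll\frac X{\log X}.$$
Since $\nu(q^*)=1$ for primes $q>X^{1/10}$, the sum is $\asymp X/\log X$. Choose
$d\in[-X,X]$ with probability proportional to $\nu(d)$. Define $\chi$ from
$\chi_d$ by replacing the values at the primes $p\mid d$, $p\leq X^{1/10}$, with
independent fair signs.

Let $m\leq e^{100V}\leq X^{1/10}$. If $m$ is a square, then $\chi(m)=1$.
Otherwise let $a>1$ be the product of the primes which divide $m$ to an odd
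power. Given $d$, the mean of $\chi(m)$ is $\chi_d(a)$. As a function of $d$,
this is a non-principal Dirichlet character of modulus at most $4a$. Its sum
over the multiples of any fixed integer in $[-X,X]$ is therefore $O(a)$.
Expanding $\nu$, we obtain
$$\E\chi(m)\ll X^{1/5}a\,\frac{\log X}X\ll X^{-3/5}.$$
So $\chi$ is $n$-admissible, with the $\xi(p)$ fair signs.

If $d=q^*$ with $X^{1/10}<q\leq X$, then $\chi=\chi_{q^*}$, and this value of
$d$ has probability $\gg(\log X)/X$. By Theorem \ref{theo2}, the number of
exceptional primes is $O(\epsilon X/\log X+X^{1/10})$. This completes the proof
of Theorem \ref{theo1}. \qed

\begin{thebibliography}{CGPS}

\bibitem[ABH]{ABH} L.-P. Arguin, D. Belius and A. J. Harper, Maxima of a
randomized Riemann zeta function, and branching random walks, Ann. Appl. Probab.
27 (2017), 178--215.

\bibitem[A]{A} M. Aymone, Sign changes of the partial sums of a random
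multiplicative function III: Average, preprint (2024).

\bibitem[BM]{BM} R. C. Baker and H. L. Montgomery, Oscillations of quadratic
$L$-functions, in: Analytic Number Theory (Allerton Park, 1989), Progr. Math.
85, Birkh\"auser, 1990, 23--40.

\bibitem[BEK]{BEK} P. Borwein, T. Erd\'elyi and G. K\'os, Littlewood-type
problems on $[0,1]$, Proc. London Math. Soc. 79 (1999), 22--46.

\bibitem[CGPS]{CGPS} B. Conrey, A. Granville, B. Poonen and K. Soundararajan,
Zeros of Fekete polynomials, Ann. Inst. Fourier 50 (2000), 865--889.

\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, Nodal domains of Maass
forms I, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem[H1]{H1} A. J. Harper, Moments of random multiplicative functions, I:
Low moments, better than squareroot cancellation, and critical multiplicative
chaos, Forum Math. Pi 8 (2020), e1.

\bibitem[H2]{H2} A. J. Harper, The typical size of character and zeta sums is
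$o(\sqrt x)$, arXiv:2301.04390.

\bibitem[JZ]{JZ} J. Jung and S. Zelditch, Number of nodal domains and singular
points of eigenfunctions of negatively curved surfaces with an isometric
involution, J. Differential Geom. 102 (2016), 37--66.

\bibitem[KLM]{KLM} O. Klurman, Y. Lamzouri and M. Munsch, Sign changes of short
character sums and real zeros of Fekete polynomials, arXiv:2403.02195.

\bibitem[MV]{MV} H. L. Montgomery and R. C. Vaughan, Multiplicative Number
Theory I: Classical Theory, Cambridge University Press, 2007.

\bibitem[PP]{PP} R. Pemantle and Y. Peres, Critical random walk in random
environment on trees, Ann. Probab. 23 (1995), 105--140.

\bibitem[P]{P} G. P\'olya, Verschiedene Bemerkungen zur Zahlentheorie,
Jahresber. Deutsch. Math.-Verein. 28 (1919), 31--40.

\bibitem[S]{S} A. Selberg, On the zeros of Riemann's zeta-function, Skr. Norske
Vid. Akad. Oslo I (1942), no. 10.

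\bibitem[WX]{WX} X. Wu and X. Xiao, Uniform restriction lower bounds and
nongeodesic common nodal curves in integrable systems, arXiv:2610.23836.

\bibitem[Z]{Z} S. Zelditch, Logarithmic lower bound on the number of nodal
domains, J. Spectr. Theory 6 (2016), 1047--1086.

\end{thebibliography}
\end{document}
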